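\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{ques}[teo]{Question}
\newtheorem{teoi}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[teo]{Remark}
\newtheorem{exa}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\Gm}{\Gamma}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\spt}{\operatorname{supp}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\ld}{\operatorname{in}}

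\begin{document}

\begin{center}
\Large Linear recurrence, a Dirichlet principle for subspaces\\ and the Liouville property of solvable groups
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{.7cm}

\centerline{\textsc{Abstract}}

\begin{center}
\parbox{11.5cm}{\small
It is shown that a solvable group which has the lamplighter group $(\zz/2\zz)\wr\zz^3$ as a subgroup, or as a section, is not Liouville for any non-degenerate measure of finite entropy.
The same holds for every wreath product over a transient graph, and recurrent graphs give sharp lower bounds on the entropy.
As a consequence, the Liouville property passes from a solvable group to its finitely generated subgroups which are linear in positive characteristic.
The main tool is a Dirichlet principle for linear actions over an arbitrary field: the expected dimension of the span of a random orbit is at least a capacity, defined with flags of subspaces in place of functions.
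Finally, for extensions of diffusive groups by nilpotent torsion groups, it is shown that if one simple random walk is not Liouville, then every non-degenerate random walk has entropy at least of order $n/(\log n)^2$.
}
\end{center}

\section{Introduction}\label{s-intro}

A countable group $\Gm$ is {\bfseries $\mu$-Liouville}, for a probability measure $\mu$, if every bounded function $u$ satisfying $u(x)=\sum_g u(xg)\mu(g)$ is constant.
The measures of interest are {\bfseries non-degenerate}: their support generates $\Gm$ as a semigroup.
When such a measure has finite entropy, $\Gm$ is $\mu$-Liouville exactly when the entropy $H(\mu^n)$ of the $n$-th convolution power is $o(n)$ (Derriennic \cite{Der}, Kaimanovich \& Vershik \cite{KV}).
The Liouville property implies amenability and passes to quotients.
Two other permanence questions have long been asked about it (see Amir, Angel, Matte Bon \& Vir\'ag \cite[\S1.2]{AAMV}): whether it is the same for all simple random walks, which is the stability problem, and whether it is inherited by subgroups.

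The basic amenable groups without this property are the lamplighter groups $(\zz/2\zz)\wr\zz^d$ with $d\geq3$ \cite{KV}.
Erschler \cite{Ers} showed that they are not Liouville for any non-degenerate measure of finite entropy.
Erschler \& Frisch \cite{EF} extended this to the triangular linear groups which have a three-dimensional wreath product in one of their metabelian blocks, and showed that there is no other obstruction in positive characteristic.
Their arguments concern nilpotent-by-Abelian groups.
For a general solvable group containing $(\zz/2\zz)\wr\zz^3$, the best bound we are aware of is $H(\mu^n)\geq cn^{3/5}$, which comes from the return probability (Pittet \& Saloff-Coste \cite{PSC1,PSC2}) and says nothing about the Liouville property.
The difficulty is that the random walk leaves the subgroup at once, and that the conjugates of a lamp which it meets outside may satisfy many relations.

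The first result is that, in a solvable group, such relations never help.
A {\bfseries section} of $\Gm$ is a quotient of a subgroup.
Let $B$ be a finitely generated group acting transitively on an infinite set $X$.
Fix $o\in X$ and a symmetric finitely supported probability measure $P$ whose support generates $B$.
Let $p_j(x,y)$ be the transition probabilities of the random walk induced by $P$ on $X$, and let
\[
\G_n(X):=\sum_{j=0}^{n-1}p_j(o,o).
\]
The set $X$ is {\bfseries transient} if this sequence is bounded.

\begin{teoi}\label{teoA}
Let $\Gm$ be a countable virtually solvable group which has a section isomorphic to a permutational wreath product $L\wr_X B$, with $L$ non-trivial.
For every non-degenerate probability measure $\mu$ of finite entropy on $\Gm$, there is a $c>0$ such that
\[
H(\mu^n)\geq c\,\frac{n}{\G_n(X)}\qquad\text{for all }n\geq1.
\]
In particular, if $X$ is transient, for instance if the section is $(\zz/2\zz)\wr\zz^3$ or $\zz\wr\zz^3$, then $\Gm$ is not $\mu$-Liouville.
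\end{teoi}

This is a special case of Theorem \ref{teomain}, in which $\Gm$ is arbitrary and only the lamps have to lie in a virtually solvable normal subgroup.
The measure is not assumed to be symmetric or to have any moment, and the section may have infinite index and be arbitrarily distorted.
The entropy assumption is needed, since every countable amenable group carries a non-degenerate Liouville measure \cite{KV}.

Theorem \ref{teoA} determines which wreath products with Abelian lamps, and which free solvable groups, occur inside solvable Liouville groups (Examples \ref{exawr} and \ref{exafree}).
Together with \cite{EF}, it shows that a finitely generated linear group in positive characteristic embeds in a virtually solvable Liouville group only if it is itself Liouville (Corollary \ref{corlin}).
It also has content in the recurrent case: a section $(\zz/2\zz)\wr\zz^2$ forces $H(\mu^n)\geq cn/\log n$, which is sharp, whereas the return probability of this section only gives $n^{1/2}$.

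The proof comes down to linear algebra.
Let a countable group $G$ act linearly on a vector space $V$, let $v\in V$ be non-zero, and let $(Z_n)$ be the random walk on $G$ driven by $\mu$, with $Z_0=e$.
The quantity to be estimated is
\[
r_n(\mu,v):=\ee\,\dim\Span(Z_0v,\dots,Z_{n-1}v).
\]
If $G$ permutes a basis containing $v$, this is an expected range.
Its growth rate is then an escape probability (Kesten, Spitzer \& Whitman, see \cite[\S4]{Spi}), which the Dirichlet principle compares with that of any subgroup.
The second result is that such a principle holds in every representation, provided that functions with values in $[0,1]$ are replaced by {\bfseries flags}, that is, by non-increasing families $f=(F_t)_{0<t<1}$ of finite-dimensional subspaces.
Flags have a natural size $\|f\|$ and a natural distance $d$ (Definition \ref{dfnflag}).

\begin{teoi}\label{teoB}
For every field, every linear action of a countable group $G$, every probability measure $\mu$ on $G$, every non-zero vector $v$ and every $n\geq0$,
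\[
r_{n+1}(\mu,v)\;\geq\;\inf_f\Big(\|f\|^2+\frac n2\sum_{g\in G}\mu(g)\,d(f,gf)^2\Big),
\]
where the infimum is over the flags all of whose subspaces contain $v$.
\end{teoi}

This is Theorem \ref{teodir}.
The right-hand side is monotone in the weights $\mu(g)$ and can only decrease on passing to a submodule or to a quotient.
So it can be estimated inside a section, which is not visible on the left-hand side.
The flag which proves the inequality is the Harder--Narasimhan filtration \cite{HN} of the random span.

Theorem \ref{teoB} also gives a counterpart to the recurrence criterion of Gournay \cite{Go}, which was the starting point of this paper.
He showed that an element whose centraliser is a recurrent set acts trivially on bounded harmonic functions.
The converse fails, already in polycyclic groups.
In an elementary Abelian or torsion-free Abelian normal subgroup, however, an element which acts trivially must be \emph{linearly recurrent}, a condition which does not involve the measure (Corollary \ref{corker}).

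The last result concerns the stability problem.
Call a random walk on a finitely generated group {\bfseries diffusive} if $\ee|Z_n|^2=O(n)$, where $|\cdot|$ is a word length.
For diffusive walks, Theorem \ref{teoB} can be reversed up to a logarithmic factor, and this has the following consequence.

\begin{teoi}\label{teoC}
Let $\Gm$ be a finitely generated group and let $N\lhd\Gm$ be a nilpotent torsion group.
Assume that $\Gm$ is not Liouville for some non-degenerate measure whose image on $\Gm/N$ is diffusive.
Then, for every non-degenerate measure $\mu$ of finite entropy on $\Gm$, there is a $c>0$ such that $H(\mu^n)\geq cn/(\log n)^2$ for all $n\geq2$.
\end{teoi}

This is proved in Section \ref{s-gen}.
It applies for instance when $\Gm/N$ is a lamplighter group over $\zz$.
For such groups, entropy $o\big(n/(\log n)^2\big)$ for one simple random walk makes all of them Liouville.
For general groups, the corresponding conclusion follows from Peres \& Zheng \cite{PZ} when the entropy is $O(n^\beta)$ with $\beta<\tfrac12$.

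Several ingredients come from earlier work.
The scalar product of filtrations is standard (see Chen \cite[\S5.4]{Chen}), and Cornut \cite{Cor} describes Harder--Narasimhan filtrations as projections for the resulting metric; Proposition \ref{propbar} is a version of this for a random subspace.
Polishchuk \& Ryan \cite{PR} use the same geometry for almost invariant subspaces.
Lemma \ref{lemperm} adapts an averaging argument of Bartholdi \cite{Bar1}, who has recently also transferred F\o lner's condition to arbitrary modules \cite{Bar2}.
The passage from dimension to entropy in Lemma \ref{lement} follows the method of \cite{Ers} and \cite{EF}.
We have not found Theorem \ref{teoB}, or the capacity which appears in it, in the literature.

The two permanence questions are not settled here for arbitrary groups.
In particular, we do not know whether solvability can be removed from Theorem \ref{teoA} (Question \ref{ques}).

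\section{Flags and barycentres}\label{s-flag}

Let $V$ be a vector space, of any dimension, over a field $\kk$.
From now on, \emph{subspace} means finite-dimensional subspace.
For two subspaces, let
\[
[U:U']:=\dim U-\dim(U\cap U')=\dim\big((U+U')/U'\big).
\]
This vanishes exactly when $U\subset U'$, and the second expression shows that
\begin{equation}\label{eqind}
[U:U'']\leq[U:U']+[U':U''],\qquad
\Big[\sum_jU_j:\sum_jU'_j\Big]\leq\sum_j[U_j:U'_j].
\end{equation}

\begin{dfn}\label{dfnflag}
A {\bfseries flag} is a non-increasing family $f=(F_t)_{0<t<1}$ of subspaces such that $\int_0^1\dim F_t\,dt<\infty$.
For two flags $f=(F_t)$ and $f'=(F'_t)$, let
\[
\langle f,f'\rangle:=\int_0^1\!\!\int_0^1\dim(F_s\cap F'_t)\,ds\,dt,\qquad
\|f\|^2:=\langle f,f\rangle=\int_0^12t\dim F_t\,dt,
\]
\[
d(f,f')^2:=\|f\|^2+\|f'\|^2-2\langle f,f'\rangle.
\]
A flag is {\bfseries pinned at} $v\in V$ if $v\in F_t$ for all $t$.
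\end{dfn}

A subspace $W$ is identified with the constant flag, so that $\langle f,W\rangle=\int_0^1\dim(F_t\cap W)\,dt$.
Linear automorphisms of $V$ act on flags and preserve all these quantities.
The model to keep in mind is a function $\varphi:X\to[0,1]$, with $F_t\subset\kk[X]$ spanned by $\{\varphi>t\}$; on such flags, $d$ is the distance of $\ell^2(X)$.

\begin{lem}\label{lemdist}
Let $f$, $f'$ and $f''$ be flags.
\begin{itemize}
\item[(a)] $d(f,f')^2=D(f,f')+D(f',f)$, where $D(f,f'):=2\iint_{s<t}[F_t:F'_s]\,ds\,dt$.
\item[(b)] $d(f,f'')\leq d(f,f')+d(f',f'')$.
\item[(c)] For $0<a<1$, $\ \int_a^1[F_t:F'_{t-a}]\,dt\leq d(f,f')^2/(2a)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) One has $\|f\|^2=2\iint_{s<t}\dim F_t$, and, cutting the square along its diagonal,
$\langle f,f'\rangle=\iint_{s<t}\big(\dim(F_t\cap F'_s)+\dim(F'_t\cap F_s)\big)$.

(b) Let $0<\theta<1$ and, for $s<t$, let $u:=\theta s+(1-\theta)t$.
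By \eqref{eqind}, $[F_t:F''_s]\leq[F_t:F'_u]+[F'_u:F''_s]$.
Integrate the first term in the variables $(u,t)$ and the second one in the variables $(s,u)$ to get
$D(f,f'')\leq\theta^{-1}D(f,f')+(1-\theta)^{-1}D(f',f'')$.
In the same way, $D(f'',f)\leq(1-\theta)^{-1}D(f'',f')+\theta^{-1}D(f',f)$.
Add the two inequalities and take the infimum over $\theta$.

(c) As $[F_t:F'_s]$ is non-decreasing in $s$, one has $a\,[F_t:F'_{t-a}]\leq\int_{t-a}^t[F_t:F'_s]\,ds$.
Integrate over $t$ and use (a).
\end{proof}

A random finite set $W\subset X$ has a mean, the function $x\mapsto\pp(x\in W)$.
The next proposition provides a substitute for random subspaces.

\begin{prop}\label{propbar}
Let $W$ be a random subspace of $V$, taking countably many values, with $\ee\dim W<\infty$.
There is a flag $f$, the {\bfseries barycentre} of $W$, such that
\begin{itemize}
\item[(a)] $\ee\langle f',W\rangle\leq\langle f',f\rangle$ for every flag $f'$;
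\item[(b)] $\ee\langle f,W\rangle=\|f\|^2$;
\item[(c)] $f$ is pinned at every vector which belongs to $W$ almost surely.
\end{itemize}
\end{prop}

\begin{proof}
For a subspace $U$ and $t>0$, let
\[
\beta(U):=\ee\dim(U\cap W),\qquad\Lambda_t(U):=\beta(U)-t\dim U,\qquad m(t):=\sup_U\Lambda_t(U).
\]
Since $(U+U')\cap W$ contains $(U\cap W)+(U'\cap W)$,
\begin{equation}\label{eqsuper}
\beta(U+U')+\beta(U\cap U')\geq\beta(U)+\beta(U').
\end{equation}
The dimension satisfies this with equality, so $\Lambda_t$ satisfies \eqref{eqsuper} as well.

\emph{Maximisers are nested.}
Let $s<t$, and assume that $U$ maximises $\Lambda_s$ and that $U'$ maximises $\Lambda_t$.
By \eqref{eqsuper},
\[
\Lambda_s(U+U')+\Lambda_t(U\cap U')\geq\Lambda_s(U)+\Lambda_t(U')+(t-s)\,[U':U],
\]
which forces $U'\subset U$.

\emph{Maximisers exist.}
One has $m(t)=\max_k(b_k-tk)$, where $b_k:=\sup_{\dim U=k}\beta(U)\leq\ee\dim W$.
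For $t$ bounded away from $0$, only finitely many $k$ compete.
So, outside a discrete subset of $]0,\infty[$, the maximum is attained at a single $k$, and there is an $\eta>0$ such that $\Lambda_t(U)>m(t)-2\eta$ implies $\dim U=k$.
If $\Lambda_t(U)$ and $\Lambda_t(U')$ both exceed $m(t)-\eta$, then $\Lambda_t(U\cap U')>m(t)-2\eta$ by \eqref{eqsuper}.
Hence $U$, $U'$ and $U\cap U'$ have the same dimension, and $U=U'$.
Thus exactly one subspace $F_t$ has $\Lambda_t(F_t)>m(t)-\eta$, and it maximises $\Lambda_t$.
Between two consecutive exceptional values of $t$, the $F_t$ are nested and have the same dimension, so they are equal.
At an exceptional value, let $F_t$ be the subspace attached to an adjacent interval; it maximises $\Lambda_t$ by continuity.
Note that $F_t=0$ for $t>1$, since $\beta(U)\leq\dim U$.

\emph{Upper bound on $\beta$.}
By \eqref{eqsuper} and the maximality of $F_t$, every subspace $U$ satisfies
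\begin{equation}\label{eqstar}
\beta(U)-\beta(U\cap F_t)\leq\beta(U+F_t)-\beta(F_t)\leq t\,[U:F_t].
\end{equation}
Let $h>0$, $U_0:=U$, and $U_i:=U\cap F_{ih}$ for $i\geq1$.
Applied to $U_{i-1}$ and $t=ih$, \eqref{eqstar} reads $\beta(U_{i-1})-\beta(U_i)\leq ih\,(\dim U_{i-1}-\dim U_i)$.
Summing over $i$ gives $\beta(U)\leq h\sum_{i\geq0}\dim U_i$, and letting $h\to0$,
\begin{equation}\label{equp}
\beta(U)\leq\int_0^1\dim(U\cap F_t)\,dt.
\end{equation}

\emph{Lower bound on $\beta$.}
Let $0<s<1$ and $t_i:=s+ih$.
The maximality of $F_{t_i}$ gives $\beta(F_{t_i})-\beta(F_{t_{i+1}})\geq t_i\,(\dim F_{t_i}-\dim F_{t_{i+1}})$.
Summing over $i\geq0$ and letting $h\to0$,
\begin{equation}\label{eqlow}
\beta(F_s)\geq s\dim F_s+\int_s^1\dim F_t\,dt=\int_0^1\dim(F_s\cap F_t)\,dt.
\end{equation}

As $\beta\leq\ee\dim W$, \eqref{eqlow} shows that $f:=(F_t)_{0<t<1}$ is a flag.
Integrating \eqref{equp} with $U=F'_s$ gives (a), and integrating \eqref{eqlow} gives the reverse inequality when $f'=f$, hence (b).
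Finally, if $v\in W$ almost surely and $v\notin F_t$, then \eqref{eqstar} with $U=\kk v$ gives $1\leq t$.
This proves (c).
\end{proof}

\section{Linear capacity and a Dirichlet principle}\label{s-dir}

Let a countable group $G$ act linearly on $V$, let $\mu$ be a probability measure on $G$, and let $v\neq0$.
The random walk is $Z_n:=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$.
Let $W_n:=\Span(Z_0v,\dots,Z_{n-1}v)$ and $r_n=r_n(\mu,v):=\ee\dim W_n$.
The span of $Z_1v,\dots,Z_nv$ is the image by $g_1$ of a copy of $W_n$, so that
\begin{equation}\label{eqinc}
r_{n+1}-r_n=\pp\big(v\notin\Span(Z_1v,\dots,Z_nv)\big).
\end{equation}
In particular, $n\mapsto r_n$ is concave.

\begin{dfn}\label{dfncap}
The {\bfseries energy} of a flag $f$ and the {\bfseries linear capacity} of $v$ at time $T\geq0$ are
\[
\En_\mu(f):=\frac12\sum_{g\in G}\mu(g)\,d(f,gf)^2,\qquad
\Capa_{\mu,T}(v):=\inf_{f\text{ pinned at }v}\big(\|f\|^2+T\,\En_\mu(f)\big).
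\]
If $G$ is generated by a finite set $S$, then $v$ is {\bfseries linearly recurrent} if there are flags $f$ pinned at $v$ for which $\max_{s\in S}d(f,sf)$ is arbitrarily small.
\end{dfn}

By Lemma \ref{lemdist}(b), $d(f,gf)\leq|g|\max_{s\in S}d(f,sf)$, so linear recurrence does not depend on $S$.

\begin{teo}\label{teodir}
Let $T\geq0$ and $q:=T/(T+1)$.
Let $\tau$ be independent of the random walk, with $\pp(\tau\geq j)=q^j$ for all $j\geq0$.
Then
\[
\ee\dim W_{\tau+1}\geq\Capa_{\mu,T}(v).
\]
In particular, $r_{n+1}(\mu,v)\geq\Capa_{\mu,n}(v)$ for every integer $n\geq0$.
\end{teo}

\begin{proof}
Let $W:=W_{\tau+1}$ and $W^-:=\Span(Z_1v,\dots,Z_\tau v)$, so that $W=\kk v+W^-$.
With probability $1-q$, one has $\tau=0$ and $W^-=0$.
Conditionally on $\tau\geq1$, one has $W^-=g_1W'$, where $W'$ has the law of $W$ and is independent of $g_1$.
Let $\rho:=\pp(v\notin W^-)$.
Taking dimensions, and using $\ee\dim W\leq T+1<\infty$,
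\begin{equation}\label{eqrho}
\ee\dim W=\rho+q\,\ee\dim W,\qquad\text{that is,}\qquad\ee\dim W=\frac{\rho}{1-q}.
\end{equation}

Let $f$ be the barycentre of $W$; it is pinned at $v$.
Adding $v$ to $W^-$ increases each $\dim(F_t\cap W^-)$ by at most $1$, and does nothing if $v\in W^-$.
So, by Proposition \ref{propbar}(b) and then (a),
\begin{align*}
\|f\|^2=\ee\langle f,W\rangle
&\leq\rho+\ee\langle f,W^-\rangle
=\rho+q\sum_g\mu(g)\,\ee\langle g^{-1}f,W'\rangle\\
&\leq\rho+q\sum_g\mu(g)\,\langle g^{-1}f,f\rangle
=\rho+q\big(\|f\|^2-\En_\mu(f)\big).
\end{align*}
Dividing by $1-q$ and using \eqref{eqrho} gives $\|f\|^2+T\En_\mu(f)\leq\ee\dim W$.

For $T=n$ one has $\ee\tau=n$, so that $\ee\dim W=\ee\,r_{\tau+1}\leq r_{n+1}$ by concavity.
\end{proof}

It remains to bound the capacity from below.
The next two lemmas carry a flag first to a permutation module, and then to a function.

\begin{lem}\label{lemres}
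Let $p$ be a prime and let $V$ be a vector space over $\ff_p$ or over $\qq$.
Let $E$ be an additive subgroup of $V$, and let $\phi$ be a homomorphism from $E$ to an $\ff_p$-vector space.
For a flag $f$ in $V$, let $\Phi f:=\big(\phi(F_t\cap E)\big)_t$.
Then $\Phi f$ is a flag, $\|\Phi f\|\leq\|f\|$ and $d(\Phi f,\Phi f')\leq d(f,f')$.
\end{lem}

\begin{proof}
Let $U$ and $U'$ be subspaces of $V$, let $k:=[U:U']$ and $A:=(U\cap E)/(U\cap U'\cap E)$.
The group $A$ embeds in the $k$-dimensional space $U/(U\cap U')$, so $\dim_{\ff_p}A/pA\leq k$.
This is clear over $\ff_p$.
Over $\qq$, any $k+1$ elements of $A$ satisfy a relation with coprime integer coefficients, and this relation remains non-trivial modulo $p$.

The quotient of $\phi(U\cap E)$ by its intersection with $\phi(U'\cap E)$ is a quotient of $A/pA$.
Hence $[\phi(U\cap E):\phi(U'\cap E)]\leq[U:U']$.
The case $U'=0$ gives the first two claims, and Lemma \ref{lemdist}(a) gives the third.
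\end{proof}

\begin{lem}\label{lemperm}
Let $X$ be a countable set.
There is a map $f\mapsto\varphi_f$ from flags in $\kk[X]$ to non-negative functions in $\ell^2(X)$, equivariant under all permutations of $X$, such that
\[
\|\varphi_f\|_2\leq\|f\|,\qquad\|\varphi_f-\varphi_{f'}\|_2\leq d(f,f'),
\]
and such that $\sum_{x\in\spt w}\varphi_f(x)\geq1$ whenever $f$ is pinned at $w\neq0$.
\end{lem}

\begin{proof}
Fix a total order $\prec$ on $X$.
For a subspace $U$, let $\ld(U)$ be the set of maxima of the supports of its non-zero vectors.
By Gaussian elimination $|\ld(U)|=\dim U$, and $U\subset U'$ implies $\ld(U)\subset\ld(U')$.
Let $\varphi_f^\prec(x)$ be the Lebesgue measure of $\{t\mid x\in\ld(F_t)\}$.
Then
\[
\sum_{x\in X}\varphi_f^\prec(x)\,\varphi_{f'}^\prec(x)=\int_0^1\!\!\int_0^1\big|\ld(F_s)\cap\ld(F'_t)\big|\,ds\,dt\geq\langle f,f'\rangle,
\]
because $\ld(F_s\cap F'_t)\subset\ld(F_s)\cap\ld(F'_t)$.
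There is equality when $f'=f$, since the $F_t$ are nested.
So $\varphi_f^\prec$ satisfies the two displayed inequalities of the statement.
If $f$ is pinned at $w$, then $\varphi^\prec_f$ equals $1$ at the maximum of $\spt w$.

Now let $\prec$ be induced by independent uniform labels in $[0,1]$, and let $\varphi_f:=\ee\,\varphi_f^\prec$.
The inequalities survive by convexity, and the law of $\prec$ is invariant under permutations.
\end{proof}

\begin{prop}\label{propcap}
Let $G$ act linearly on a vector space $V$ over $\ff_p$ or $\qq$.
Let $B<G$, $X$ and $P$ be as in the introduction.
Let $E$ be a $B$-invariant additive subgroup of $V$, let $\phi:E\to\ff_p[X]$ be a $B$-equivariant homomorphism, and let $v\in E$ satisfy $\phi(v)\neq0$.
If $\nu$ is a probability measure on $G$ with $\spt\nu\supset\spt P$, then there is a $c>0$ such that
\[
r_n(\nu,v)\geq c\,\frac n{\G_n(X)}\qquad\text{for all }n\geq1.
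\]
\end{prop}

\begin{proof}
Let $0<a\leq1$ be such that $\nu\geq aP$, and let $K$ be the self-adjoint operator on $\ell^2(X)$ with kernel $p_1(x,y)$.
Let $f$ be pinned at $v$.
Then $\Phi f$ is pinned at $w:=\phi(v)$.
The maps of Lemmas \ref{lemres} and \ref{lemperm} are $B$-equivariant, so $\varphi:=\varphi_{\Phi f}$ satisfies
\[
\|f\|^2+n\,\En_\nu(f)\geq a\Big(\|\varphi\|_2^2+\frac n2\sum_gP(g)\|\varphi-g\varphi\|_2^2\Big)=a\,\langle\varphi,A\varphi\rangle,
\]
where $A:=I+n(I-K)=(n+1)(I-qK)$ and $q:=n/(n+1)$.
By the Cauchy--Schwarz inequality, for every $x\in X$,
\begin{equation}\label{eqcs}
\varphi(x)^2\leq\langle\varphi,A\varphi\rangle\,\langle\delta_x,A^{-1}\delta_x\rangle=\frac{\langle\varphi,A\varphi\rangle}{n+1}\sum_{j\geq0}q^jp_j(x,x).
\end{equation}
By the strong Markov property, the sum of the $p_j(x,x)$ over any $n$ consecutive values of $j$ is at most $\sum_{j<n}p_j(x,x)$.
Since $q^n\leq\frac12$, the last series in \eqref{eqcs} is at most $2\sum_{j<n}p_j(x,x)$.
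If $x$ is at distance $\ell$ from $o$, then $p_{j+2\ell}(o,o)\geq p_\ell(o,x)^2p_j(x,x)$.
So there is a $C$ such that this series is at most $C\,\G_n(X)$ for all $x\in\spt w$ and all $n$.

As $\varphi(x)\geq1/|\spt w|$ for some $x\in\spt w$, it follows that $\Capa_{\nu,n}(v)\geq c'n/\G_n(X)$ for some $c'>0$.
Theorem \ref{teodir} and the inequality $r_{n+1}\leq2r_n$ conclude the proof.
\end{proof}

\begin{rmk}\label{rmksharp}
The first inequality of Theorem \ref{teodir} is an equality when $V=\kk[X]$ is a permutation module, $v=o$ is a basis vector and $\mu$ is symmetric.
Indeed, let $R:=\sum_jq^jp_j(o,o)$, where $p_j$ now refers to $\mu$.
Then $\rho$ is the probability that the induced walk does not return to $o$ by time $\tau$, which is $1/R$.
So $\ee\dim W_{\tau+1}=(T+1)/R$ by \eqref{eqrho}, while Lemma \ref{lemperm} and \eqref{eqcs} give $\Capa_{\mu,T}(o)\geq(T+1)/R$.
In this case Theorem \ref{teodir} is the classical Dirichlet principle.
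\end{rmk}

\section{Extensions and transient sections}\label{s-ext}

Two standard facts will be used.

First, let $\mu$ be non-degenerate, and call $\nu:=(\frac12\delta_e+\frac12\mu)^\ell$ a {\bfseries lazy power} of $\mu$.
For $\ell$ large, its support contains any prescribed finite set.
It has the same bounded harmonic functions as $\mu$ (see \cite[Lemma 6.1]{Go}).
Since $\nu^n$ is a mixture of the $\mu^j$ with $j\leq\ell n$, and $H(\mu^j)$ is non-decreasing in $j$,
\begin{equation}\label{eqlazy}
H(\nu^n)\leq H(\mu^m)+\log(m+1)\qquad\text{for all }m\geq\ell n.
\end{equation}

Second, let $\nu$ have finite entropy and let $N\lhd\Gm$.
If every bounded $\nu$-harmonic function is constant on the $N$-cosets, then
\begin{equation}\label{eqrel}
H(Z_n)-H(Z_nN)=o(n).
\end{equation}
Indeed, the walks on $\Gm$ and on $\Gm/N$ then have the same Poisson boundary, and the asymptotic entropy of a walk is the differential entropy of its Poisson boundary \cite[Theorem 3.1]{KV}.

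Let $M\lhd\Gm$ be an elementary Abelian $p$-group or a torsion-free Abelian group.
Then $\Gm$ acts by conjugation on the vector space $V:=M$, respectively $V:=M\otimes\qq$, and $r_n$ refers to this action.
For $v\in M\setminus\{e\}$, let $\Sigma_v:=\langle v\rangle$ in the first case and $\Sigma_v:=\{e,v\}$ in the second.

\begin{lem}\label{lement}
Let $M$ and $v$ be as above, and let $\nu$ be a probability measure on $\Gm$ whose support contains $\Sigma_v$.
\begin{itemize}
\item[(a)] If $\nu$ has finite entropy, there is a $c>0$ such that $H(Z_n)-H(Z_nM)\geq c\,r_n(\nu,v)$ for all $n$.
\item[(b)] If $M$ is elementary Abelian and $r_n(\nu,v)=o(n)$, then every bounded $\nu$-harmonic function $u$ satisfies $u(xv)=u(x)$ for all $x\in\Gm$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\nu=\theta\sigma+(1-\theta)\nu_0$, where $0<\theta<1$ and $\sigma$ is uniform on $\Sigma_v$.
Each step $g_j$ is then, with probability $\theta$, a \emph{switch} $v^{a_j}$ drawn from $\sigma$, and is otherwise drawn from $\nu_0$.
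Let $J$ be the set of switch times, and let $Y_n$ be the product $g_1\cdots g_n$ with the switches deleted.
Writing $M$ additively and $gv$ for the conjugate of $v$ by $g$,
\begin{equation}\label{eqsw}
Z_n=\Big(\sum_{j\in J,\ j\leq n}a_j\,Y_{j-1}v\Big)\cdot Y_n.
\end{equation}
In particular $Z_nM=Y_nM$ and $Z_nv=Y_nv$.
Let $W_n^*\subset W_n$ be the span of the vectors $Y_{j-1}v$ with $j\in J$ and $j\leq n$.
Let $\omega_n$ be the data of $J\cap[1,n]$ and of $Y_1,\dots,Y_n$.
Given $\omega_n$, the $a_j$ are independent and uniform.

(a) Given $\omega_n$, choose a basis of $W_n^*$ among the vectors appearing in \eqref{eqsw}.
Once the other coefficients are fixed, $Z_n$ determines the coefficients of the basis vectors.
As $Z_nM$ is a function of $\omega_n$,
\[
H(Z_n)-H(Z_nM)\geq H(Z_n\mid\omega_n)\geq(\log2)\,\ee\dim W_n^*.
\]
The event $j\in J$ is independent of the first $j-1$ steps, so
\[
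\ee\dim W_n^*=\theta\sum_{j=1}^n\pp\big(Z_{j-1}v\notin W^*_{j-1}\big)\geq\theta\sum_{j=1}^n\pp\big(Z_{j-1}v\notin W_{j-1}\big)=\theta\,r_n(\nu,v).
\]

(b) Let $j_1<j_2<\cdots$ be the elements of $J$, let $Y'_0:=e$ and $Y'_k:=Y_{j_k}=Y_{j_k-1}$.
Then $(Y'_k)$ is a random walk with independent identically distributed increments, of law $\nu'$ say.
With $m:=\lceil2k/\theta\rceil$, the law of large numbers gives
\[
r_k(\nu',v)\leq r_m(\nu,v)+k\,\pp(j_k\geq m)=o(k).
\]
By \eqref{eqinc} applied to $\nu'$, the vector $v$ lies almost surely in the span of $Y'_1v,Y'_2v,\dots$
Hence $\pp(v\notin W_n^*)\to0$.
By \eqref{eqsw}, the law of $Z_n$ given $\omega_n$ is uniform on the coset $W_n^*Y_n$.
It is therefore invariant under left multiplication by $v$ when $v\in W_n^*$, and
\[
|u(xv)-u(x)|=\big|\ee\,[u(xvZ_n)-u(xZ_n)]\big|\leq2\|u\|_\infty\,\pp(v\notin W_n^*)\to0.\qedhere
\]
\end{proof}

\begin{dfn}\label{dfnlamps}
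Let $N\lhd\Gm$.
\begin{itemize}
\item $N$ is {\bfseries layered} if there is an ascending series $(N_\lambda)$ of normal subgroups of $\Gm$, indexed by ordinals and continuous at limit ordinals, which goes from $\{e\}$ to $N$ and whose factors are Abelian or finite.
\item Let $B<\Gm$ be finitely generated and act transitively on an infinite set $X$.
Then $N$ {\bfseries carries lamps over $X$} if there are a subgroup $M<N$ normalised by $B$, a prime $p$, and a non-zero $B$-equivariant homomorphism $\phi:M\to\ff_p[X]$.
\end{itemize}
\end{dfn}

A virtually solvable normal subgroup is layered, by the derived series of its solvable radical.
If a section of $\Gm$ carries lamps over $X$, then so does $\Gm$: take the preimage of $M$, and lift $P$ to a symmetric finitely supported measure, whose support generates the new group $B$.
Finally, $L\wr_XB$ carries lamps over $X$, with $M=\bigoplus_XC$ for any non-trivial cyclic subgroup $C<L$.
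So the next theorem, with $N=\Gm$, contains Theorem \ref{teoA}.

\begin{teo}\label{teomain}
Let $\Gm$ be a countable group and let $N$ be a layered normal subgroup which carries lamps over $X$.
Let $\mu$ be a non-degenerate probability measure of finite entropy on $\Gm$.
Then there is a $c>0$ such that $H(\mu^n)\geq cn/\G_n(X)$ for all $n\geq1$.
If $X$ is transient, then some bounded $\mu$-harmonic function is not constant on the $N$-cosets.
\end{teo}

\begin{proof}
The series can be refined so that each factor is finite, elementary Abelian or torsion-free Abelian.
Indeed, let $(p_k)$ be a sequence in which every prime occurs infinitely often.
In an Abelian group, the kernels of multiplication by $p_1\cdots p_k$ are characteristic, have elementary Abelian successive quotients, and exhaust the torsion subgroup.

Let $\lambda$ be the least ordinal such that $\phi(M\cap N_\lambda)\neq0$.
It is a successor, $\lambda=\kappa+1$.
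Let $A:=N_\lambda/N_\kappa$, and let $E$ be the image of $M\cap N_\lambda$ in $A$.
As $\phi$ vanishes on $M\cap N_\kappa$, it induces a non-zero $B$-equivariant homomorphism $E\to\ff_p[X]$, still denoted by $\phi$.
Its image is infinite, because the supports of the translates of a non-zero vector cover $X$.
So $A$ is not finite, and it is an elementary Abelian $p$-group or a torsion-free Abelian group.
Let $V$ be the corresponding vector space, on which $\Gm$ acts by conjugation, and choose $v\in E$ with $\phi(v)\neq0$.

Let $\nu$ be a lazy power of $\mu$ whose support contains $\spt P$ and a lift of each element of $\Sigma_v$.
Let $(Z_n)$ be the walk driven by $\nu$.
Lemma \ref{lement}(a), applied in $\Gm/N_\kappa$, and Proposition \ref{propcap} give
\begin{equation}\label{eqfinal}
H(Z_n)-H(Z_nN)\geq H(Z_nN_\kappa)-H(Z_nN_\lambda)\geq c_1\,r_n(\nu,v)\geq c_2\,\frac n{\G_n(X)}.
\end{equation}

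Since $X$ is infinite, $\G_n(X)=O(\sqrt n)$ (see Woess \cite[\S14]{Woe}), so the logarithmic term in \eqref{eqlazy} is negligible.
As $\G_n(X)$ is non-decreasing, \eqref{eqlazy} and \eqref{eqfinal} give the bound on $H(\mu^n)$ for large $n$.
It extends to all $n\geq1$ because $H(\mu)>0$, the group being infinite.
If $X$ is transient, then \eqref{eqfinal} contradicts \eqref{eqrel}, which proves the last claim.
\end{proof}

The {\bfseries kernel} of $\mu$ is the normal subgroup of the $g\in\Gm$ such that $u(gx)=u(x)$ for all $x$ and all bounded $\mu$-harmonic functions $u$.
For non-degenerate $\mu$, it contains every element whose centraliser is a recurrent set \cite[\S4]{Go}.
Here is the necessary condition announced in the introduction.

\begin{cor}\label{corker}
Let $\Gm$ be finitely generated and let $M\lhd\Gm$ be elementary Abelian or torsion-free Abelian.
If $v\in M\setminus\{e\}$ lies in the kernel of some non-degenerate measure of finite entropy, then $v$ is linearly recurrent.
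\end{cor}

\begin{proof}
One may replace $M$ by the normal closure of $v$, which lies in the kernel.
Let $\nu$ be a lazy power of the measure whose support contains $\Sigma_v$ and a finite generating set.
By \eqref{eqrel} and Lemma \ref{lement}(a), $r_n(\nu,v)=o(n)$.
By Theorem \ref{teodir}, there are flags pinned at $v$ whose energy $\En_\nu$ is arbitrarily small.
\end{proof}

\section{Examples and applications}\label{s-exa}

In this section, a {\bfseries solvable Liouville group} is a countable virtually solvable group which is Liouville for at least one non-degenerate measure of finite entropy.

\begin{exa}[A transient orbit with a small span]\label{exasmall}
Let $\zz^3$ act on $V=\ff_2(x)$ through multiplication by $x$, $x+1$ and $x^2+x+1$, and let $v=1$.
The orbit of $v$ is free, hence transient.
However, the vectors coming from the cube $[-m,m]^3$ are fractions with a common denominator and with numerators of degree at most $8m$.
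So $r_n=O(\sqrt n)$ for the simple random walk, and $v$ is linearly recurrent by Theorem \ref{teodir}.
Counting distinct conjugates of a lamp is therefore not enough to prove Theorem \ref{teoA}.
\end{exa}

\begin{exa}[Wreath products]\label{exawr}
Let $L$ be a non-trivial finitely generated Abelian group and let $B$ be an infinite, finitely generated, virtually solvable group.
Then $L\wr B$ is a section of a solvable Liouville group if and only if $B$ is virtually $\zz$ or $\zz^2$.
Indeed, all other such $B$ are transient by Varopoulos' theorem \cite[Theorem 3.24]{Woe}, and Theorem \ref{teoA} applies.
If $B$ is recurrent, then $L\wr B$ is itself Liouville for simple random walks (see \cite[Example 5.1]{Go}).

For $B=\zz^2$, one has $\G_n\asymp\log n$.
So every virtually solvable group with a section $L\wr\zz^2$ satisfies $H(\mu^n)\geq cn/\log n$ for $n\geq2$.
This is the order of the entropy on $(\zz/2\zz)\wr\zz^2$ itself.
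If the group is finitely generated and $\mu$ has a finite first moment, then $\ee|Z_n|$ satisfies the same lower bound, since $H(\mu^n)\leq C(1+\ee|Z_n|)$.
\end{exa}

\begin{exa}[Free solvable groups]\label{exafree}
Let $F$ be free of finite rank $m\geq2$, and let $k\geq2$.
Then $F/F^{(k)}$ is a section of a solvable Liouville group if and only if $m=k=2$.
Indeed, let $X:=F/F^{(k-1)}$.
The Magnus embedding \cite{Mag} realises $F^{(k-1)}/F^{(k)}$ as a non-zero submodule of $\zz[X]^m$.
Projecting to a suitable coordinate and reducing modulo a suitable prime shows that $F/F^{(k)}$ carries lamps over $X$.
The group $X$ is transient unless $m=k=2$, and in that case $F/F^{(k)}$ is Liouville for simple random walks (see \cite[Example 5.2]{Go}).
\end{exa}

The next application uses the classification of Erschler \& Frisch \cite[Corollaries C and D]{EF}, in the following form.
Let $A$ be a finitely generated linear group in characteristic $p$, with an upper triangular subgroup $A_0$ of finite index.
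For $i<j$, let $M_{ij}$ be the group of unipotent $a\in A_0$ whose square submatrix with indices $i,\dots,j$ differs from the identity at most in its corner $a_{ij}$.
If some simple random walk on $A$ is not Liouville, then some block of $A_0$ contains $(\zz/p\zz)\wr\zz^3$.
This means that, for some $i<j$, there is an $m\in M_{ij}$ with $m_{ij}\neq0$, and the character $\chi(a):=a_{ii}/a_{jj}$ takes on $A_0$ three values which are algebraically independent over $\ff_p$.

\begin{cor}\label{corlin}
Let $A$ be a finitely generated linear group over a field of positive characteristic.
Then $A$ is a section of a solvable Liouville group if and only if the simple random walks on $A$ are Liouville.
\end{cor}

\begin{proof}
If $A$ is Liouville, then it is amenable, hence virtually solvable by the Tits alternative, and it is a section of itself.

Conversely, a section of a solvable Liouville group is virtually solvable, so $A$ is virtually triangular over the algebraic closure of the field.
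Assume that some simple random walk on $A$ is not Liouville, and let $i$, $j$, $m$ and $\chi$ be as above.
Let $B<A_0$ be generated by three elements whose images under $\chi$ are algebraically independent.
It acts on $X:=\chi(B)\cong\zz^3$, and the $\ff_p$-span of $X$ in the field is isomorphic to $\ff_p[X]$.
The group $M_{ij}$ is normal in $A_0$, the map $a\mapsto a_{ij}/m_{ij}$ is additive on it, and conjugation by $b$ multiplies this map by $\chi(b)$.
Restricting it to the subgroup generated by the $B$-conjugates of $m$ shows that $A$ carries lamps over $X$.
This contradicts Theorem \ref{teomain}.
\end{proof}

\begin{rmk}
In characteristic $0$, Theorem \ref{teoA} covers sections isomorphic to $\zz\wr\zz^3$.
There are also non-Liouville metabelian groups without three-dimensional wreath products as subgroups, such as the lamplighter--Baumslag--Solitar groups of \cite{EF}.
Their entropy is partly arithmetic and is not measured by dimensions of spans.
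No claim is made here about their overgroups.
\end{rmk}

\section{Remarks on generating sets}\label{s-gen}

Linear recurrence is independent of the generating set, so one may ask how close the capacity comes to determining $r_n$.
For diffusive walks, a dyadic chaining argument, as in the Rademacher--Menshov inequality, reverses Theorem \ref{teodir} up to a logarithmic change of time.

\begin{prop}\label{propchain}
Let $G$ be generated by a finite set $S$ and act linearly on $V$.
Let $\mu$ be a probability measure on $G$ such that $\ee|Z_j|^2\leq Dj$ for all $j$.
Then, for every flag $f$ pinned at $v$ and every $n=2^k$ with $k\geq1$,
\[
r_n(\mu,v)\leq4\|f\|^2+2Dk^2n\,\max_{s\in S}d(f,sf)^2.
\]
\end{prop}

\begin{proof}
Let $\eta:=\max_{s\in S}d(f,sf)$ and $a:=1/(4k)$.
Fix $t\in\,]\frac12,1[$.
For $0\leq i\leq k$, let $U_i$ be the sum of the subspaces $Z_jF_{t-ia}$, over the multiples $j$ of $2^i$ with $0\leq j<n$.
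Then $U_0\supset W_n$ and $U_k=F_{t-1/4}$.

Let $J_i$ be the set of odd multiples of $2^i$ in $[0,n[$; it has $n/2^{i+1}$ elements for $i<k$.
The terms of $U_i$ indexed by even multiples of $2^i$ are contained in $U_{i+1}$.
So \eqref{eqind} gives
\[
\dim W_n\leq\dim F_{t-1/4}+\sum_{i<k}\ \sum_{j\in J_i}\big[Z_jF_{t-ia}:Z_{j-2^i}F_{t-(i+1)a}\big].
\]
Integrate over $t\in\,]\frac12,1[$.
The first term on the right contributes $\int_{1/4}^{3/4}\dim F_t\,dt\leq2\|f\|^2$.
By Lemma \ref{lemdist}(c), the term indexed by $(i,j)$ contributes at most $2k\,d(Z_jf,Z_{j-2^i}f)^2$.
By Lemma \ref{lemdist}(b), the expectation of this is at most $2kD2^i\eta^2$.
Summing over $i$ and $j$ gives $\frac12r_n\leq2\|f\|^2+Dk^2n\eta^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoC}]
Let $\pi$ be a non-degenerate measure whose image on $\Gm/N$ is diffusive, and let $u$ be a non-constant bounded $\pi$-harmonic function.
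A diffusive walk has entropy $O(\sqrt n)$, so the walk on $\Gm/N$ is Liouville.
Hence $u$ is not constant on the $N$-cosets.

Refine the upper central series of $N$ as in the proof of Theorem \ref{teomain}.
This gives an ascending series $(N_\lambda)$ of normal subgroups of $\Gm$ whose factors are elementary Abelian and centralised by $N$.
The least $\lambda$ such that $u$ is not constant on the $N_\lambda$-cosets is a successor, $\lambda=\kappa+1$.
Passing to $\Gm/N_\kappa$ can only decrease the entropy of $\mu^n$.
So one may assume that $M:=N_\lambda$ is elementary Abelian, that $\Gm$ acts on it through $\Gm/N$, and that $u(xv)\neq u(x)$ for some $v\in M$ and $x\in\Gm$.

Let $\pi'$ be a lazy power of $\pi$ whose support contains $\Sigma_v$; its image on $\Gm/N$ is still diffusive.
By Lemma \ref{lement}(b), $r_n(\pi',v)$ is not $o(n)$.
By concavity, $r_n(\pi',v)\geq\varepsilon n$ for some $\varepsilon>0$ and all $n$.

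Let $\nu$ be a lazy power of $\mu$, of exponent $\ell$, whose support contains $\Sigma_v$ and a finite generating set $S$ of $\Gm$.
Then $\max_{s\in S}d(f,sf)^2\leq C\,\En_\nu(f)$ for every flag $f$.
With $T:=k^22^k$, Proposition \ref{propchain}, Theorem \ref{teodir} and Lemma \ref{lement}(a) give successively
\[
\varepsilon2^k\leq r_{2^k}(\pi',v)\leq C_1\Capa_{\nu,T}(v)\leq C_1\,r_{T+1}(\nu,v)\leq C_2\,H(\nu^{T+1}).
\]
For large $n$, take the largest $k$ such that $\ell(k^22^k+1)\leq n$.
Then $2^k$ is of order $n/(\log n)^2$, and \eqref{eqlazy} gives the required bound.
Small values of $n$ are absorbed in the constant, since $H(\mu)>0$.
\end{proof}

Symmetric finitely supported walks are diffusive on virtually nilpotent groups (Hebisch \& Saloff-Coste \cite{HSC}).
They are also diffusive on $L\wr\zz$ with $L$ finite: there, $|Z_n|$ is at most a constant times one plus the maximal displacement in $\zz$, and Doob's inequality applies.
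So Theorem \ref{teoC} covers every finitely generated extension, split or not, of one of these groups by a nilpotent torsion group.
It does not assert that the Liouville property is stable in this class, only that it can fail to be so at most for groups all of whose simple random walks have entropy at least of order $n/(\log n)^2$.

Solvability enters the proof of Theorem \ref{teoA} at one point only: it places the conjugates of some lamp in a vector space.
One would like to replace subspaces by finite subgroups, and dimension by the logarithm of the order.
The analogue of \eqref{eqsuper} remains true.
But Proposition \ref{propbar} also uses the inequality $\dim(U+U')+\dim(U\cap U')\leq\dim U+\dim U'$, and two finite subgroups may generate a much larger group.
The following therefore remains unanswered here.

\begin{ques}\label{ques}
Can a finitely generated group containing $(\zz/2\zz)\wr\zz^3$ be Liouville for a simple random walk?
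\end{ques}

\end{document}
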